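\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=2.4cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\pp}{\mathfrak p}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Generalized couplings and unique ergodicity of the damped Euler equation driven by one Brownian motion}
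\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the two-dimensional Euler equation with linear damping, driven by a single Brownian motion with a generic spatial profile, has a unique invariant measure for every positive value of the damping. The transition probabilities converge to this measure from every bounded initial vorticity. The profile does not depend on the damping. For a given damping, the same conclusion holds for a noise which acts on six Fourier modes.
\end{abstract}

\section{Introduction}

In this article we study the long time behaviour of the damped stochastic Euler equation
\begin{equation}\label{euler}
\dd\omega+(u\cdot\nabla\omega+\gamma\omega)\,\dd t=\sum_{j=1}^m\sigma_j\,\dd W^j,\qquad u=\nabla^\perp\Delta^{-1}\omega,
\end{equation}
on the two-dimensional torus. Generalized couplings yield unique ergodicity \cite{HMS11,GMR17} and convergence of transition probabilities \cite{KS18} for several of its relatives, including the Navier--Stokes, the fractionally dissipative Euler and the damped Euler--Voigt equations. These constructions use a pathwise estimate, by which two solutions approach each other once finitely many modes are controlled, and they need noise on all of these modes. For the Navier--Stokes equation, Hairer and Mattingly \cite{HM06} removed the second requirement: one fixed finite-dimensional noise works for all viscosities.

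For \eqref{euler} already the first ingredient is missing, since the flow can amplify perturbations of arbitrarily high frequency at a rate larger than $\gamma$. The ergodic theory of this equation was described as far from reach in \cite{CGV14}. Uniqueness of the invariant measure and convergence to it were posed as a problem by Shirikyan; see \cite[Section 1.3]{KTW26}. Existence of an invariant measure was proved in \cite{BF20}. The uniqueness results we know from the literature require strong damping: see \cite{BFZ26} for bounded additive noise, and \cite{KTW26} for multiplicative noise under a strong joint condition on damping and noise.

Our main result, Theorem \ref{generic}, settles the problem for generic noise of any finite rank, including rank one, and for all $\gamma>0$ at once. Thus the phenomenon found in \cite{HM06}, a finite-dimensional noise which works however weak the dissipation is, persists without viscosity. We derive it from Theorem \ref{criterion}, which gives explicit conditions for smooth noise.

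The idea is the following. A high frequency perturbation located at $x$, with crests in the direction $e$, has its energy multiplied in time $T$ by $e^{-2\gamma T}|DX_T(x)e|^{-2}$, where $X$ is the Lagrangian flow; cf.\ \cite{V96}. For a matrix of determinant one, the average of the second factor over $e$ equals $1$. So any damping suffices if $e$ is randomized independently of the subsequent stretching. Similar observations underlie the theory of moment Lyapunov exponents \cite{BS88} and mixing estimates for passive scalars \cite{BFP24,DD25}. In our case, however, the direction and the stretching are functions of the same Brownian path. We separate them by means of a weak, rapidly oscillating component of the profile. A moving particle sees this component as a new noise, almost independent of the one which drives the large scales, and the resulting small shears rotate $e$. This is Proposition \ref{ray}, the core of the paper. It relies on a bound for $\|\nabla u\|_\infty$ which is uniform in time for every $\gamma>0$; we obtain it by refining the classical propagation of Dini continuity, see \cite{K02}.

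The remaining finitely many modes are treated by known ideas. Compensating a compact part of the linearization by a shift of the noise, using only density of the range of the control operator, is the method of \cite{KNS20}. Its version for white noise, with cylindrical shifts and contraction in the logarithmic mean, appears in \cite{LL26,LLS26}. The criteria there assume a pathwise bound on the non-compact part, which we do not have. The density of the range is proved by the quadratic variation argument of \cite{MP06}, adapted to non-differentiable vorticity.

The results are stated in Section \ref{main} and proved in Sections \ref{s3}--\ref{s5}. Three auxiliary propositions are proved in the appendices.

\section{Main results}\label{main}
\subsection{Basic definitions and notation}

Let $\TT^2=\R^2/(2\pi\Z)^2$, $k^\perp=(-k_2,k_1)$ and $\K=\nabla^\perp\Delta^{-1}$. All vorticities and profiles are real and have zero mean. Let $H$ be the Sobolev space $H^{-1}$ with the norm $|\omega|_H=\|\K\omega\|_2$. The state space is $E=H\cap L^\infty$ with the metric $d(\omega,\omega')=1\wedge|\omega-\omega'|_H$. The corresponding Kantorovich distance between measures is also denoted by $d$. The profiles $\sigma=(\sigma_1,\dots,\sigma_m)$ belong to $\Sp^m$, where $\Sp$ is the Banach space with the norm
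$$
\|f\|_{\Sp}=\sum_{k\ne0}|\hat f(k)|\log^4(2+|k|).
$$
Smooth functions are dense in $\Sp$, and $\|\K f\|_{C^1}\le C\|f\|_\Sp$. We show in Section \ref{s3} that for $\sigma\in\Sp^m$ equation \eqref{euler} defines a Markov process in $E$. Its transition probabilities are denoted by $P_t(\omega,\cdot)$. We call $(\sigma,\gamma)$ \emph{stable} if there is a unique invariant probability measure $\mu$ on $E$ and
$$
\sup_{\|\omega\|_\infty\le R}d\big(P_t(\omega,\cdot),\mu\big)\to0,\quad t\to\infty,\qquad R>0.
$$

We write $M(t)=\|\omega(t)\|_\infty$ and $S(t)=\|\nabla u(t)\|_\infty$. The flow of $u$ is $X_{s,t}$, and $X_t=X_{0,t}$. Put $\ell(x,y)=1+\log(\operatorname{diam}\TT^2/|x-y|)$ and
$$
\osc_f(s)=\sup_{\ell(x,y)\ge s}|f(x)-f(y)|,\qquad \|f\|_*=\|f\|_\infty+\sup_{s\ge0}s^2\osc_f(s).
$$
We use the following standard facts; see \cite{Y63} and \cite[Chapter 8]{MB02}.
\begin{itemize}
\item For smooth $\sigma$, equation \eqref{euler} is solved pathwise, as an equation for $\omega-\sigma\cdot W$. For each $\omega_0\in E$ and each piecewise continuous path with $W_0=0$ there is a unique solution with locally bounded $M$, and
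\begin{equation}\label{lag}
\omega(t,X_ty)=e^{-\gamma t}\omega_0(y)+\sigma(X_ty)\cdot W_t-\int_0^te^{-\gamma(t-s)}(\gamma\sigma+u(s)\cdot\nabla\sigma)(X_sy)\cdot W_s\,\dd s.
\end{equation}
\item A dyadic decomposition of the kernel of $\K$ gives
\begin{equation}\label{vel}
|u(x)-u(y)|\le C_0|x-y|\int_0^{\ell(x,y)}\osc_\omega(s)\,\dd s.
\end{equation}
It also shows that $\nabla\K$ maps $\|\cdot\|_*$-bounded sets to equicontinuous sets. By \eqref{vel}, $S\le C\|\omega\|_*$, and $X_{s,t}$ changes $\ell$ at most by the factor $\exp(2C_0\int_s^tM)$.
\item If $\widetilde\omega$ solves the same equation as $\omega$ up to an additional force $g\,\dd t$, then
\begin{equation}\label{energy}
|\widetilde\omega(t)-\omega(t)|_H\le e^{\int_0^tS}\Big(|\widetilde\omega_0-\omega_0|_H+\int_0^t|g|_H\Big).
\end{equation}
\end{itemize}
If $\ell(\Phi x,\Phi y)\ge\theta\ell(x,y)$ with $\theta\le1$, or if $\mathrm{Lip}\,\Phi\le e^s$ with $s\ge0$, then, respectively,
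\begin{equation}\label{comp}
\|f\circ\Phi\|_*\le\theta^{-2}\|f\|_*,\qquad \|f\circ\Phi\|_*\le(1+\eps)\|f\|_*+C_\eps s^2\|f\|_\infty .
\end{equation}
Hence, by \eqref{lag}, for smooth $\sigma$ the norm $\|\omega(t)\|_*$ is bounded on finite intervals in terms of $\|\omega_0\|_*$ and $\sup|W|$.

\subsection{Main theorems}

Our first result concerns a noise which is fixed once and for all.

\begin{theorem}\label{generic}
For every $m\ge1$ there is a dense $G_\delta$ subset of $\Sp^m$ such that, for each $\sigma$ in this set, $(\sigma,\gamma)$ is stable for all $\gamma>0$.
\end{theorem}

The second result involves two conditions on smooth profiles. Put $B(f,g)=\K f\cdot\nabla g+\K g\cdot\nabla f$. The first one is the usual bracket condition.
\begin{itemize}
\item[(A)] The smallest linear space $\mathcal H(\sigma)$ which contains all $\sigma_j$ and is invariant under all $B(\sigma_j,\cdot)$ is dense in $H$.
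\end{itemize}
The second one ensures that particles keep moving. Put $v_j=\K\sigma_j$. For divergence free fields, let $\pp(v,w)=\nabla\Delta^{-1}\dv(v\cdot\nabla w)$; this form is symmetric.
\begin{itemize}
\item[(B)] For each $k\in\{e_1,e_2,e_1+e_2,e_1-e_2\}$ one of the following holds.
\begin{itemize}
\item[(B1)] The functions $k\cdot v_1,\dots,k\cdot v_m$ have no common zero.
\item[(B2)] With $v=v_1$, the functions $f_i=(v\cdot\nabla)^i(k\cdot v)$, $i=0,1,2$, have no common zero in $\{v\ne0\}$. At each zero of $v$, the matrix $\nabla v$ is invertible, $k$ is not an eigenvector of $(\nabla v)^\top$, and $\pp(v,v)\ne0$.
\end{itemize}
\end{itemize}

\begin{theorem}\label{criterion}
Let $\sigma^0$ be smooth and satisfy {\rm(B)}. Fix $0<\gamma_0<\gamma_1$ and indices $j_1,j_2\in\{1,\dots,m\}$, which may coincide. Define $\sigma^N$ by
$$
\sigma^N\cdot\dd W=\sigma^0\cdot\dd W+a\cos(Nx_1)\,\dd W^{j_1}+a\cos(Nx_2)\,\dd W^{j_2},\qquad a=e^{-\sqrt{\log N}}.
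$$
Then there is $N_0$ such that $(\sigma^N,\gamma)$ is stable whenever $N\ge N_0$, $\gamma\in[\gamma_0,\gamma_1]$, and $\sigma^N$ satisfies {\rm(A)}.
\end{theorem}

\begin{corollary}\label{six}
For each $\gamma>0$ and all sufficiently large $N$, the noise with the six profiles
$$
\cos x_1,\quad\sin x_1,\quad\cos(x_1+x_2),\quad\sin(x_1+x_2),\quad a\cos Nx_1,\quad a\cos Nx_2
$$
gives a stable pair.
\end{corollary}

\begin{remark}
We do not know whether the first four modes in Corollary \ref{six} suffice by themselves. The generic profiles of Theorem \ref{generic} give $C^1$ forces in the velocity equation, and we do not claim genericity in $C^\infty$. We do not estimate the rate of convergence.
\end{remark}

\section{Proofs of Theorem \ref{generic} and Corollary \ref{six}}\label{s3}

In this section we deduce these two statements from Theorem \ref{criterion}. For smooth $f=(f_1,\dots,f_m)$ and an integer $n\ge0$, define the \emph{layer} $\zeta_n^f$ by $\zeta^f_n(t)=0$ for $t<n$ and
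$$
\zeta_n^f(t,X_{n,t}y)=\int_n^{t\wedge(n+1)}e^{-\gamma(t-s)}f(X_{n,s}y)\cdot\dd W_s,\qquad t\ge n.
$$
Then $\omega(t)=e^{-\gamma t}\omega_0\circ X_t^{-1}+\sum_n\zeta_n^\sigma(t)$. The next proposition is proved in Appendix A.

\begin{proposition}\label{apriori}
Let $\sigma$ be smooth, $\|\sigma\|_\Sp\le R$ and $\gamma\in[1/R,R]$. The following holds with constants $C,c>0$ and $q<1$ which depend only on $R$ and $m$.

I. For each $f,n$ there is $Z=Z_n^f\ge0$ with $\E e^{cZ^2}\le C$ such that, with $\bar M=\sup_{[n,n+1]}M$ and $Q=C\|f\|_\Sp(\sqrt{1+\bar M}+Z)$,
$$
\|\zeta_n^f(t)\|_*\le Qe^{-\gamma(t-n)}\Big(1+\int_n^tS\Big)^2,\qquad t\ge n.
$$

II. $\E M(1)\le qM(0)+C$ and $\E\sup_{t\le1}M(t)\le C(1+M(0))$.

III. There is a Borel function $F$ with $1+\|\omega\|_*^{32}\le F(\omega)\le e^{C(1+\|\omega\|_*)}$ such that
$$
\E F(\omega(1))\le qF(\omega_0)+C,\qquad \E\sup_{t\le1}\|\omega(t)\|_*^{32}\le CF(\omega_0).
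$$
\end{proposition}

Consider two solutions with the same $W$ and with data $(\omega_0,\sigma,\gamma)$ and $(\omega_0',\sigma',\gamma')$. Yudovich's energy estimate, applied to $u'-u-\K(\sigma'-\sigma)\cdot W$, shows that $\sup_{s\le t}|\omega'-\omega|_H\to0$ as $|\omega_0'-\omega_0|_H+\|\sigma'-\sigma\|_\Sp+|\gamma'-\gamma|\to0$. This is uniform as long as the data, $W$, and the sup-norms of both solutions stay bounded. By statement II, approximation by smooth profiles therefore gives, for every $\sigma\in\Sp^m$, a unique solution with locally bounded $M$. It is a Markov process,
\begin{equation}\label{Mbound}
\sup_{t\ge0}\E M(t)\le C(1+M(0)),
\end{equation}
and $P_t(\omega,\cdot)$ is uniformly continuous in $(\omega,\sigma,\gamma)$ when $\|\omega\|_\infty$, $\|\sigma\|_\Sp$ and $|\log\gamma|$ are bounded. In particular,
$$
\Delta(t,R)=\sup_{\|\omega\|_\infty,\|\omega'\|_\infty\le R}d\big(P_t(\omega,\cdot),P_t(\omega',\cdot)\big)
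$$
is continuous in $(\sigma,\gamma)$.

\begin{lemma}\label{delta}
If $\inf_t\Delta(t,n)<1/n$ for infinitely many $n$, then $(\sigma,\gamma)$ is stable.
\end{lemma}
\begin{proof}
If $\Delta(t,n)<1/n$, then \eqref{Mbound} and the Markov property give $\Delta(t+s,R)\le C(1+R)/n$ for all $s\ge0$. Hence $\Delta(t,R)\to0$ as $t\to\infty$. Using \eqref{Mbound} again, we see that $P_t(0,\cdot)$ is a Cauchy family. Its limit $\mu$ is carried by $E$, since $\|\cdot\|_\infty$ is lower semicontinuous on $H$. It is invariant by \eqref{Mbound} and the uniform continuity stated above. The required convergence follows, and it implies uniqueness.
\end{proof}

The next proposition is proved in Appendix B.

\begin{proposition}\label{AB}
In $(C^\infty)^m$, condition {\rm(A)} holds on a residual set, and condition {\rm(B)} holds on an open dense set.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{generic}]
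Let $U_n$ be the set of $\sigma\in\Sp^m$ such that for each $\gamma\in[1/n,n]$ there is $t$ with $\Delta(t,n)<1/n$. By continuity of $\Delta$ and compactness of the interval, $U_n$ is open. Take $j_1=j_2=1$. By Proposition \ref{AB} and Baire's theorem, there is a dense set of smooth $\sigma^0$ such that $\sigma^0$ satisfies (B) and every $\sigma^N$ satisfies (A). For these, $\sigma^N\in U_n$ for large $N$ by Theorem \ref{criterion}, while $\|\sigma^N-\sigma^0\|_\Sp\le Ca\log^4N\to0$. So $U_n$ is dense. By Lemma \ref{delta}, $\bigcap_nU_n$ is the required set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{six}]
Let $\sigma^0$ consist of the first four profiles and two zeros, and take $j_1=5$, $j_2=6$. Condition (B1) holds because no $k\ne0$ is parallel to both $(1,0)$ and $(1,1)$. These two vectors generate $\Z^2$ and have different lengths. By \cite[Section 4]{HM06}, the iterated brackets of the corresponding sines and cosines then span all trigonometric polynomials of zero mean, which gives (A).
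\end{proof}

\section{Proof of Theorem \ref{criterion}}\label{s4}

From now on $\sigma=\sigma^N$, and $N$ is large in terms of $\sigma^0,\gamma_0,\gamma_1$. The constants in Proposition \ref{apriori} do not depend on $N$. Put
$$
\lambda=\lfloor(\log N)^{1/16}\rfloor,\qquad T=\lambda^{12},\qquad \C=\{\omega:F(\omega)\le4T^2\}.
$$
Let $G$ be the event on which
\begin{itemize}
\item $\|\omega(t)\|_*\le\lambda$ for $t\le T$;
\item $|W_t-W_s|\le\lambda|t-s|^{1/3}$ for $s,t\le T$ with $|t-s|\le1$;
\item $Z_n^f\le\lambda$ for $n<T$, where $f=\sigma^N-\sigma^0$.
\end{itemize}
By Proposition \ref{apriori}, uniformly in $\omega_0\in\C$,
\begin{equation}\label{Gc}
\PP(G^c)\le CT^2\lambda^{-32}+o(1)=o(1),\qquad \E\Big(\int_0^T\|\omega(t)\|_*\,\dd t\Big)^2\le CT^2 .
\end{equation}
The following estimate is proved in Section \ref{s5}.

\begin{proposition}\label{ray}
For large $N$, all $\omega_0\in\C$, $x\in\TT^2$ and unit vectors $e$,
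$$
\E\,1_G\,|DX_T(x)e|^{-2}\le e^{\gamma T/2}.
$$
\end{proposition}

Let $\|\omega_0\|_*<\infty$. The operators $U_{s,t}\rho=\rho\circ X_{s,t}^{-1}$ and $B_t\rho=\dv(\omega(t)\K\rho)$ on $H$ have norms at most $\exp\int_s^tS$ and $M(t)$. The flow of the linearized equation $\partial_t\rho+u\cdot\nabla\rho+\gamma\rho+B_t\rho=0$ is thus given by Duhamel's formula, and
\begin{equation}\label{duh}
J_{s,t}=e^{-\gamma(t-s)}U_{s,t}-\int_s^te^{-\gamma(r-s)}J_{r,t}B_rU_{s,r}\,\dd r,\qquad \|J_{s,t}\|\le\exp\Big(C\int_s^t\|\omega\|_*\Big).
\end{equation}
If $\omega_0$ and $W$ converge uniformly and $\|\omega_0\|_*$ stays bounded, then the solutions converge uniformly, by \eqref{energy} and equicontinuity. Then $B_t$ converges in norm, while $U_{s,t}$, and hence $J_{s,t}$, converge strongly. Put $J=J_{0,T}$ and $\A\beta=\int_0^TJ_{s,T}\,\sigma\cdot\dot\beta_s\,\dd s$ for $\dot\beta\in L^2([0,T],\R^m)$. The next proposition is proved in Appendix B.

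\begin{proposition}\label{range}
If {\rm(A)} holds and $\|\omega_0\|_*<\infty$, then the range of $\A$ is a.s.\ dense in $H$.
\end{proposition}

We treat high frequencies first. Let $\Pi_L$ be the projection on the modes $|k|\le L$.

\begin{lemma}\label{high}
For large $N$ there is $L$ such that, whenever $\omega_0\in\C$, $|\rho|_H\le1$ and $\Pi_L\rho=0$,
$$
\E\log\big(e^{-\gamma T/4}+|J\rho|_H\big)\le-\gamma T/5 .
$$
\end{lemma}
\begin{proof}
Fix $N$. Here $o(1)$ refers to $L\to\infty$ and is uniform in $\omega_0$, in $\rho$ and on $G$. On $G$, the fields $\nabla u(t)$ are bounded and equicontinuous, so the maps $X_t$ lie in a fixed compact set of $C^1$ diffeomorphisms. The functions $\varphi\circ X_t$ with $\|\varphi\|_{H^2}\le1$ then form a precompact subset of $H^1$, whence $\|U_{0,t}\rho\|_{H^{-2}}=o(1)$. Approximating $\omega(t)$ uniformly by smooth functions gives $|B_tg|_H\le\eps|g|_H+C_\eps\|g\|_{H^{-2}}$. By \eqref{duh}, we obtain $J\rho=e^{-\gamma T}U\rho+o(1)$, where $U=U_{0,T}$.

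Put $A=DX_T$ and $\psi=((-\Delta)^{-1}U\rho)\circ X_T$. Then $\|\psi\|_2=o(1)$ and
$$
|U\rho|_H^2=\langle\rho,\psi\rangle=\int|A^{-\top}\nabla\psi|^2 .
$$
Choose a deterministic smooth partition $\sum_i\chi_i^2=1$ and points $x_i$ such that, on $G$, $|A(x_i)^{-\top}\xi|^2\le2|A(x)^{-\top}\xi|^2$ for all $x\in\operatorname{supp}\chi_i$ and all $\xi$. Then
$$
\sum_i\int|A(x_i)^{-\top}\nabla(\chi_i\psi)|^2\le2|U\rho|_H^2+o(1).
$$
We apply the Cauchy--Schwarz inequality to $\langle\rho,\psi\rangle=\sum_i\langle\chi_i\rho,\chi_i\psi\rangle$ in the orthonormal Fourier basis. Since $|A^{-\top}k|=|Ak^\perp|$, this gives
$$
|U\rho|_H^2\le2\sum_i\sum_{k\ne0}|\widehat{\chi_i\rho}(k)|^2\,|A(x_i)k^\perp|^{-2}+o(1).
$$
From $\chi_i\rho=\operatorname{curl}(\chi_i\K\rho)-\nabla^\perp\chi_i\cdot\K\rho$ we get $\sum_{i,k}|\widehat{\chi_i\rho}(k)|^2|k|^{-2}\le1+o(1)$. Proposition \ref{ray} now yields $\E1_G|J\rho|_H^2\le Ce^{-3\gamma T/2}$ for large $L$. Hence
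$$
\PP\big(|J\rho|_H>e^{-\gamma T/4}\big)\le\PP(G^c)+Ce^{-\gamma T}.
$$
By \eqref{Gc}, \eqref{duh} and the Cauchy--Schwarz inequality, this event contributes at most $\gamma T/100$ to the expectation if $N$ is large. Outside it, the logarithm is at most $\log2-\gamma T/4$.
\end{proof}

We now fix $N$. Until the end of the section, unnumbered constants may depend on it. Call $\beta=\beta(W)$ an \emph{admissible shift} if it is a path starting at $0$, piecewise linear on a dyadic partition of $[0,T]$, whose increments are $C_c^\infty$ functions of the increments of $W$ on this partition. A finite-dimensional change of variables gives
\begin{equation}\label{TV}
\|\mathrm{Law}(W+\delta\beta(W))-\mathrm{Law}(W)\|_{TV}\le C_\beta\,\delta .
\end{equation}
Given $\rho_0\in E$ with $\|\rho_0\|_\infty\le1$, put $\delta=|\rho_0|_H$. Let $\widetilde\omega$ start from $\omega_0+\rho_0$ and be driven by $W+\delta\beta$. Put $\rho=\widetilde\omega-\omega$ and $\Xi=1+\sup_{t\le T}(|W_t|+\|\omega(t)\|_*)$. By \eqref{energy},
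\begin{equation}\label{crude}
\sup_{t\le T}|\rho(t)|_H\le C_\beta\,\delta\exp\int_0^TS,
\end{equation}
with $C_\beta=1$ if $\beta=0$. We claim that, for small $\delta$,
\begin{equation}\label{sup}
\Xi^2\le\log(1/\delta)\quad\Longrightarrow\quad\|\rho(t)\|_\infty\le e^{-\gamma t}\|\rho_0\|_\infty+\frac1{\log(1/\delta)},\quad t\le T.
\end{equation}
Indeed, \eqref{lag} gives $\|\widetilde\omega\|_\infty\le e^{C\Xi}$. Hence $\|\K\rho\|_\infty\le C|\rho|_H^{1/2}\|\rho\|_\infty^{1/2}\le\delta^{1/2}e^{C\Xi}$, and $|\widetilde X_t-X_t|$ obeys a bound of the same form. By \eqref{lag} again,
$$
|\widetilde\omega(t,\widetilde X_ty)-\omega(t,X_ty)|\le e^{-\gamma t}\|\rho_0\|_\infty+\delta^{1/2}e^{C\Xi}.
$$
Finally, $|\omega(t,X_ty)-\omega(t,\widetilde X_ty)|\le C\Xi\log^{-2}(1/\delta)$, which proves \eqref{sup}.

\begin{lemma}\label{block}
There are $r_0\in(0,1)$ and finitely many admissible shifts with the following property. If $\omega_0\in\C$ and $0<\|\rho_0\|_\infty\le r_0$, then one of these shifts, chosen measurably in $(\omega_0,\rho_0)$, gives
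$$
\E\log\big(e^{-\gamma T/4}+|\rho(T)|_H/\delta\big)\le2-\gamma T/5 .
$$
\end{lemma}
\begin{proof}
The set $\C$ lies in a closed $\|\cdot\|_*$-ball, which is compact in the sup-norm. Take $\omega_0$ in this ball and $g$ in the unit ball of $\Pi_LH$. We first find an admissible $\beta$ with
\begin{equation}\label{low}
\E\log\big(1+e^{\gamma T/4}|Jg+\A\beta|_H\big)<1 .
\end{equation}
Fix a dense sequence of dyadic piecewise linear paths. Among its first $n$ members, select the first one with $|Jg+\A\beta|_H<e^{-\gamma T/4}$, and select $0$ if there is none. By Proposition \ref{range} and dominated convergence, this choice satisfies \eqref{low} for large $n$. It is a limit in probability of uniformly bounded admissible shifts with values in the same finite-dimensional space, so one of these satisfies \eqref{low} too.

For fixed $\beta$, the integrand in \eqref{low} is continuous in $(\omega_0,g)$. It is at most $C_\beta\Xi$, and $\E\Xi^2$ is bounded on the ball. So \eqref{low} is an open condition, and finitely many shifts serve all $(\omega_0,g)$. We use the first one which serves $g=\Pi_L\rho_0/\delta$. Together with Lemma \ref{high}, this gives
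$$
\E\log\big(e^{-\gamma T/4}+|J\rho_0/\delta+\A\beta|_H\big)\le1-\gamma T/5 .
$$
On the other hand,
$$
\rho(T)=J\rho_0+\delta\A\beta-\int_0^TJ_{s,T}\dv(\rho\,\K\rho)\,\dd s,\qquad|\dv(\rho\,\K\rho)|_H\le\|\rho\|_\infty|\rho|_H .
$$
By \eqref{crude} and \eqref{sup}, the integral is $o(\delta)$ as $r_0\to0$, uniformly on sets where $\Xi$ is bounded. Both logarithms are bounded in absolute value by $C\Xi$, so the lemma follows by uniform integrability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
We first show that for each $\eps>0$ there is $r>0$ such that
\begin{equation}\label{equi}
\sup_nd\big(P_{nT}(0,\cdot),P_{nT}(\widetilde\omega_0,\cdot)\big)\le2\eps\qquad\text{if }\|\widetilde\omega_0\|_\infty\le r.
\end{equation}
Let $\omega$ start from $0$ and $\widetilde\omega$ from $\widetilde\omega_0$. Denote by $\omega_n,\rho_n$ the values of $\omega$ and $\widetilde\omega-\omega$ at time $nT$, and put $\delta_n=|\rho_n|_H$. Let $\vartheta$ be the first $n$ with $\delta_n>\sqrt r\,e^{-n/2}$ or $\|\rho_n\|_\infty>r_0$. On $[nT,(n+1)T]$ we shift the noise of $\widetilde\omega$ as in Lemma \ref{block} if $n<\vartheta$, $\omega_n\in\C$ and $\delta_n>0$. Otherwise we do not shift it. By \eqref{TV}, the whole shifted noise is within total variation distance $C\sqrt r$ of a Brownian motion.

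Put $y_n=\log(e^{-\gamma T/4}+\delta_{n+1}/\delta_n)$, with $0/0=0$, and $\Phi_n=F(\omega_n)^{1/2}$. By Proposition \ref{apriori} and \eqref{crude}, there are $C_1,C_2\ge1$, independent of $N$, such that
$$
\E[\Phi_{n+1}|\F_{nT}]\le\Phi_n/2+C_1,\qquad\E[y_n|\F_{nT}]\le C_2(T+\Phi_n),
$$
the latter in the absence of a shift. If $\omega_n\notin\C$, then $\Phi_n>2T$. If $\omega_n\in\C$, then Lemma \ref{block} applies. In both cases, since $T$ is large,
$$
\E[y_n+4C_2\Phi_{n+1}|\F_{nT}]\le4C_2\Phi_n-1\quad\text{on }\{n<\vartheta\}.
$$
Therefore $\delta_n\le Cr\exp(\mathcal M_n-n)$ for $n\le\vartheta$, where $\mathcal M$ is a martingale. Since $\sup_n\E F(\omega_n)<\infty$, its increments are bounded in $L^2$ uniformly in $n$ and $\widetilde\omega_0$. For the same reason, the analogues $\Xi_n$ of $\Xi$ for the successive intervals are bounded in $L^{32}$. By Kolmogorov's inequality on dyadic ranges of $n$ and by Markov's inequality, there is $b=b(\eps)$ such that, with probability at least $1-\eps$,
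$$
\mathcal M_n\le b+n/2,\qquad\Xi_n\le(b+n)^{1/4},\qquad n\ge0.
$$
On this event, for small $r$, we have $\delta_n\le\sqrt r\,e^{-n/2}$ for $n\le\vartheta$. Then \eqref{sup} gives $\|\rho_{n+1}\|_\infty\le e^{-\gamma T}\|\rho_n\|_\infty+2/\log(1/r)\le r_0$ for $n<\vartheta$. Hence $\vartheta=\infty$, and \eqref{equi} follows.

By \eqref{lag} and Gronwall's lemma, $M(t)\le e^{-\gamma t/2}M(0)+C\sup_{s\le t}|W_s|$ if the supremum is small. So from any ball of $L^\infty$ the process reaches $\{\|\omega\|_\infty\le r\}$ at a suitable time $nT$, with probability bounded below. Now run two independent copies of the process. By statement II of Proposition \ref{apriori}, the pair returns to a fixed bounded set in times of bounded expectation. Consequently, the first time $nT$ at which both copies lie in $\{\|\omega\|_\infty\le r\}$ is bounded in probability, uniformly over bounded initial data. The strong Markov property and \eqref{equi} give $\limsup_n\Delta(nT,R)\le4\eps$ for every $R$. Lemma \ref{delta} completes the proof.
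\end{proof}

\section{Proof of Proposition \ref{ray}}\label{s5}

In this section, constants depend only on $\sigma^0,\gamma_0,\gamma_1$. Put $x_t=X_t(x)$, $T_0=\lambda^9$ and $T_1=\lambda^2$. Note that $\log(1/a)\sim\lambda^8$ and $\log N\sim\lambda^{16}$.

On $G$ we have $S\le C\lambda$, so $\exp\int_0^TS\le e^{C\lambda^{13}}=N^{o(1)}$. Events of probability at most $N^{-c}$ therefore contribute $o(1)$ to the expectation. We call them \emph{negligible}; they may depend on $x$ and $e$. All pathwise estimates below hold on $G$ outside a negligible event.

We use the Burkholder inequality with the exponent $p=\lceil\log N\rceil$, whose constant is at most $\lambda^C$. A random variable exceeds three times its $L^p(\PP)$-norm with probability at most $1/N$. Whenever we use an adapted bound for an integrand, we tacitly multiply the integrand by the indicator that this bound holds.

\medskip
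\emph{Step 1. Decomposition of the vorticity.}
Write $\omega=\omega^{\rm in}+\omega^{\rm b}+\sum_n\zeta_n$, where
$$
\omega^{\rm in}(t)=e^{-\gamma t}\omega_0\circ X_t^{-1},\qquad\omega^{\rm b}=\sum_n\zeta_n^{\sigma^0},\qquad\zeta_n=\zeta_n^{\sigma^N-\sigma^0}.
$$
By \eqref{comp}, integration by parts as in \eqref{lag}, and Proposition \ref{apriori}, respectively,
\begin{equation}\label{three}
\|\omega^{\rm in}(t)\|_*\le a^2\ \ (t\ge T_0),\qquad\|\nabla\omega^{\rm b}(t)\|_\infty\le N^{o(1)},\qquad\|\zeta_n(t)\|_*\le a\lambda^Ce^{-\gamma(t-n)}.
\end{equation}
We have $\zeta_n(t)=ae^{-\gamma(t-n)}Y_n(t)\circ X_{n,t}^{-1}$ with
$$
Y_n(t,y)=\sum_{i=1}^2\int_n^{t\wedge(n+1)}e^{\gamma(s-n)}\cos(Ne_i\cdot X_{n,s}y)\,\dd W^{j_i}_s .
$$
The function $\cos Ny_i$ is the divergence of a field $R$ with $|R|\le1/N$. For area preserving $X$ we have $(\dv R)\circ X=\dv((DX)^{-1}R\circ X)$. The Burkholder inequality thus gives
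\begin{equation}\label{neg}
Y_n=\dv R_n,\qquad\sup_t\|R_n(t)\|_p\le e^{C\lambda}/N,\qquad|\zeta_n(t)|_H\le N^{-1+o(1)}.
\end{equation}

\medskip
\emph{Step 2. The particle does not stop.}
We show that, for $k$ as in (B) and for their doubles,
\begin{equation}\label{sweep}
\sup_{t\le T}\Big|\int_0^t\cos(Nk\cdot x_s)\,\dd s\Big|\le N^{-c}.
\end{equation}
For adapted processes $y,z$, write $y\vdash z$ if for each $b>0$ there is $c>0$ such that, for large $N$,
$$
\E\,1_G\,\mathrm{Leb}\{s\le T:|y_s|\le N^{-c},\ |z_s|>N^{-b}\}\le N^{-c}.
$$
This relation is transitive, and it holds if $|z|\le\lambda^C|y|$ on $G$. Also, $y\vdash z$ and $y\vdash z'$ imply $y\vdash(z,z')$. We need a simple variant of Norris's lemma \cite{N86}. Suppose that on $G$, for all $s$ and all $1/N\le\tau\le1$, either
\begin{align}
y_{s+\tau}-y_s&=z_s\cdot(W_{s+\tau}-W_s)+O(\lambda^C\tau^{2/3}),\qquad\text{or}\label{ra}\\
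y_{s+\tau}-y_s&=\tau z_s+O\big(\lambda^C(\tau^{4/3}+|y'_s|+1/N)\big),\label{rb}
\end{align}
where $y'$ is another process. Then $y\vdash z$ in the first case and $(y,y')\vdash z$ in the second.

To see this, let $\theta=N^{-b}$ with $b\le1/10$. Let $I$ be the set of times with $|y_s|,|y'_s|\le\theta^{10}$ and $|z_s|>\theta$, where $y'=0$ in the first case. Take $\tau\in[\theta^8,\theta^7]$. Under \eqref{rb}, the event $G\cap\{s,s+\tau\in I\}$ is empty. Under \eqref{ra}, it forces a conditionally Gaussian variable with standard deviation at least $c\theta\sqrt\tau$ to be $O(\lambda^C\tau^{2/3})$, so its probability is at most $\lambda^C\theta^{1/6}$. Cutting $[0,T]$ into intervals of length $\theta^7$ and using the Cauchy--Schwarz inequality, we get
$$
\E1_G\mathrm{Leb}(I)^2\le4T\theta^{-7}\int_0^T\!\!\int_0^{\theta^7}\PP(G;\,s,s+\tau\in I)\,\dd\tau\,\dd s\le\lambda^C\theta^{1/6},
$$
as required.

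The velocity satisfies $\dd u+u\cdot\nabla u\,\dd t=(\pp(u,u)-\gamma u)\,\dd t+\K\sigma\cdot\dd W$. Hence, with $v_j=\K\sigma_j^0$,
$$
u(s+\tau)-u(s)=\sum_jv_j(W^j_{s+\tau}-W^j_s)+w,\qquad\|w\|_8\le\lambda^C\tau,\quad\|\nabla w\|_\infty\le\lambda^C.
$$
We have $\|\pp(w,v)\|_8\le C\|w\|_8\|\nabla v\|_\infty$ and $\|\nabla\pp(w,v)\|_8\le C\|\nabla w\|_\infty\|\nabla v\|_\infty$. Moreover, $\|f\|_\infty\le C\|f\|_8^{3/4}\|f\|_{W^{1,8}}^{1/4}$, $W^{1,8}\subset C^{3/4}$, and $|\dot x_s|\le C\lambda$. So \eqref{ra} holds for the following pairs $(y,z)$, evaluated at $(s,x_s)$, where $\phi$ is any fixed smooth vector field:
$$
\big(\phi\cdot u,\ (\phi\cdot v_j)_j\big),\qquad\big(\pp(u,u),\ (2\pp(u,v_j))_j\big),\qquad\big(\pp(u,v_1),\ (\pp(v_j,v_1))_j\big).
$$
Next, \eqref{rb} holds for $y=f(x_s)$, $z=\nabla f\cdot u$, $y'=0$ if $f$ is smooth. It also holds for $y=u$, $z=\pp(u,u)-\gamma u$, $y'=(v_j)_j$, as one sees by integrating the velocity equation along $x_s$, and the noise term by parts.

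Let $y=k\cdot u$. Then $y\vdash(k\cdot v_j)_j$, which gives $y\vdash1$ under (B1). Under (B2) we have
$$
|v|\le C(|f_0|+|f_1|+|f_2|),\qquad|u|\le\lambda^C(|v|+|(\nabla v)u|),\qquad1\le C(|v|+|\pp(v,v)|).
$$
Since $f\vdash\nabla f\cdot u\vdash v\cdot\nabla f$ for smooth $f$, we get $y\vdash(f_0,f_1,f_2)\vdash v\vdash(\nabla v)u$, and so $y\vdash u$. Since $u\vdash(v_j)_j$, it follows that $y\vdash\pp(u,u)\vdash\pp(u,v)\vdash\pp(v,v)$. Thus again $y\vdash1$.

Consequently, $|y_s|>N^{-c}$ outside a set of times of measure $N^{-c}$, and we may assume $c\le1/10$. Cut $[0,T]$ into intervals of length $N^{-4/5}$. The process $y$ is $1/3$-H\"older with constant $\lambda^C$. So on an interval which contains a time with $|y_s|>N^{-c}$, the phase $Nk\cdot x_s$ differs by at most $\lambda^CN^{-1/15}$ from a linear function with slope of modulus at least $N^{9/10}$. This proves \eqref{sweep}.

\medskip
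\emph{Step 3. Two new noises.}
Consider the martingale in $\R^{m+2}$
$$
\mathbf M_t=\Big(W_t,\ \sqrt2\int_0^t\cos(Ne_1\cdot x_s)\,\dd W_s^{j_1},\ \sqrt2\int_0^t\cos(Ne_2\cdot x_s)\,\dd W_s^{j_2}\Big).
$$
By \eqref{sweep}, $\sup_{t\le T}|\langle\mathbf M\rangle_t-tI|\le h^8$, where $h=1/\lfloor N^{c}\rfloor$ with a small $c>0$. Put $h'=h+3h^8$. For $s\in h\Z$, let $s'$ be the first time $t$ at which the norm of $\langle\mathbf M\rangle_t-\langle\mathbf M\rangle_s$ reaches $h'$, or $s+h$ if that is earlier. Define
$$
\nu_s=\sqrt{h/h'}\,\Big(\mathbf M_{s'}-\mathbf M_s+\big(h'I-\langle\mathbf M\rangle_{s'}+\langle\mathbf M\rangle_s\big)^{1/2}\xi_s\Big).
$$
Here the $\xi_s$ are new independent standard normal vectors, added to the filtration at time $s+h$. Computing the characteristic function by means of the exponential martingale, we see that $\nu_s$ has the law $\mathcal N(0,hI)$ and is independent of $\F_s$. It is $\F_{s+h}$-measurable. Outside a negligible event, $s'=s+h$ and
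\begin{equation}\label{gauss}
|\nu_s-(\mathbf M_{s+h}-\mathbf M_s)|\le h^3,\qquad\sup_{t\in[s,s+h]}|\mathbf M_t-\mathbf M_s|\le h^{1/3}
\end{equation}
for all $s$. Let $\widehat W_t$ be the vector of the first $m$ components of $\sum_{s+h\le t}\nu_s$, and let $\G$ be the $\sigma$-algebra generated by the whole path $\widehat W$. Then $|\widehat W-W|\le2h^{1/3}$. Denote the last two components of $\nu_s$ by $\nu_s^1,\nu_s^2$. By construction,
\begin{equation}\label{indep}
(\nu_s^1,\nu_s^2)_{s\ge n}\quad\text{is independent of}\quad\G\vee\F_n .
\end{equation}

\medskip
\emph{Step 4. The large scale strain is almost $\G$-measurable.}
Let $\widehat u$ be the velocity of the solution with initial value $\omega_0$, profile $\sigma^0$ and driving path $\widehat W$. Put $\omega'=\omega^{\rm in}+\omega^{\rm b}$. By \eqref{three} and \eqref{neg}, $\omega'+\sigma^0\cdot(\widehat W-W)$ solves the same equation up to a force of $H$-norm at most $N^{-c}$, and its velocity gradient is at most $C\lambda$. By \eqref{energy} and \eqref{neg}, for some $c_1>0$,
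$$
\|\widehat u-\K\omega'\|_2+\|\widehat u-u\|_2\le N^{-4c_1}.
$$
Let $\eta_r$ be a radial mollifier supported in the disc of radius $r$, and take $r=N^{-c_1}$. Let $\widehat x_t$ be the trajectory of $\eta_r*\widehat u$ which starts from $x$. Since $\|\eta_r*\widehat u-u\|_\infty\le C\lambda r$, we have $|\widehat x_t-x_t|\le rN^{o(1)}$. Put $\widehat S(t)=\nabla(\eta_r*\widehat u)(t,\widehat x_t)$. By \eqref{three}, the $C^{1/2}$-norm of $\nabla\K\omega^{\rm b}$ is $N^{o(1)}$, and $\widehat S(t)=\nabla\K\omega^{\rm b}(t,x_t)+O(a^2)$ for $t\ge T_0$. Therefore, for $t\ge T_0$ and $|z|\le N^{-1/2}$,
\begin{equation}\label{strain}
\nabla u(t,x_t+z)=\widehat S(t)+\sum_n\nabla\K\zeta_n(t,x_t+z)+O(a^2)=\widehat S(t)+O(a^{3/4}).
\end{equation}
We replace $\widehat S(t)$ by $0$ whenever its norm exceeds $C\lambda$, with $C$ so large that \eqref{strain} is not affected. The process $\widehat S$ is traceless, adapted and $\G$-measurable. Let $\widehat A_{s,t}\in SL_2(\R)$ be its fundamental matrix. For $T_0\le n\le t\le(n+T_1)\wedge T$, Gronwall's lemma gives
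\begin{equation}\label{lin}
|X_{n,t}(x_n+z)-x_t-\widehat A_{n,t}z|\le a^{3/4}e^{C\lambda^3}|z|,\qquad|z|\le N^{-3/4}.
\end{equation}

\medskip
\emph{Step 5. The strain produced by one layer.}
Let $n,t$ be as in \eqref{lin}. Put $r_1=a^{1/4}/N$ and $r_2=a^{-1/4}/N$, and split the kernel $K$ of $\K$ into
$$
K_1=K-K*\eta_{r_1},\qquad K_2=K*(\eta_{r_1}-\eta_{r_2}),\qquad K_3=K*\eta_{r_2}.
$$
Since $K$ is harmonic off the origin, $K_1$ and $K_2$ are supported in the discs of radii $r_1$ and $r_2$ and coincide with their planar analogues. We have $|\nabla K_1|\le C|z|^{-2}$, $|\nabla^jK_2|\le C(|z|+r_1)^{-1-j}$ and $|\nabla^2K_3|\le C(|z|+r_2)^{-3}$. We estimate the three integrals
$$
I_l=\int\nabla K_l\big(x_t-X_{n,t}(x_n+z)\big)\,Y_n(t,x_n+z)\,\dd z .
$$
Integration by parts and \eqref{neg} give $|I_3|\le e^{C\lambda^3}r_2^{-1-2/p}/N\le a^{1/4}e^{C\lambda^3}$. The distribution $\nabla K_1$ annihilates constants, so
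$$
|I_1|\le e^{C\lambda^3}\int_{|z|\le r_1e^{C\lambda^3}}\sup_t|Y_n(t,x_n+z)-Y_n(t,x_n)|\,\frac{\dd z}{|z|^2}.
$$
The supremum has $L^p(\PP)$-norm at most $e^{C\lambda}N|z|$. By Minkowski's inequality, $|I_1|\le a^{1/4}e^{C\lambda^3}$.

In $I_2$, only $|z|\le r_2e^{C\lambda^3}$ matters. We replace the kernel by $\nabla K_2(-\widehat A_{n,t}z)$. By \eqref{lin}, this changes it by at most $a^{3/4}e^{C\lambda^3}(|z|+r_1)^{-2}$. We also replace $Y_n$ by
$$
\sum_i\int_n^{t\wedge(n+1)}e^{\gamma([s]-n)}\cos\big(Ne_i\cdot x_s+Ne_i\cdot\widehat A_{n,[s]}z\big)\,\dd W_s^{j_i},\qquad[s]=h\lfloor s/h\rfloor .
$$
By \eqref{lin}, this changes the adapted integrand by at most $a^{1/2}e^{C\lambda^3}$. By the inequalities of Burkholder and Minkowski, the two replacements change $I_2$ by at most $a^{1/2}e^{C\lambda^3}$.

The resulting integral can be computed. The kernel $\nabla K_2$ is even, and its Fourier transform at $N\kappa$ equals $\chi(\kappa)|\kappa|^{-2}\kappa^\perp\otimes\kappa$, where $\chi(\kappa)=\hat\eta_1(a^{1/4}\kappa)-\hat\eta_1(a^{-1/4}\kappa)$. The vectors which occur are $\kappa=\widehat A_{s,t}^{-\top}e_i$. For them, $e^{-C\lambda^3}\le|\kappa|\le e^{C\lambda^3}$, so $\chi(\kappa)\in[1/2,2]$. Moreover, $\kappa^\perp\otimes\kappa=\widehat A_{s,t}(e_i^\perp\otimes e_i)\widehat A_{s,t}^{-1}$. Using \eqref{gauss} to replace the increments of $\mathbf M$ by $\nu_s$, we arrive at
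\begin{equation}\label{kelvin}
\begin{gathered}
\nabla\K\zeta_n(t,x_t)=a\Sigma_n(t)+O(a^{6/5}),\\
\Sigma_n(t)=\sum_{i,s}c_{i,s}(t)\,\widehat A_{s,t}(e_i^\perp\otimes e_i)\widehat A_{s,t}^{-1}\,\nu_s^i,\qquad c_{i,s}(t)=\frac{e^{-\gamma(t-s)}\chi(\kappa)}{\sqrt2\,|\kappa|^2}.
\end{gathered}
\end{equation}
The sum is over $s\in h\Z$ with $n\le s$ and $s+h\le t\wedge(n+1)$. The essential point is that the coefficients $c_{i,s}$ are $\G$-measurable and \emph{positive}. By \eqref{three} and \eqref{strain}, $|\Sigma_n(t)|\le\lambda^C$, and for $t\ge T_2:=T_0+T_1$,
\begin{equation}\label{final}
\nabla u(t,x_t)=\widehat S(t)+a\sum_{t-T_1<n\le t}\Sigma_n(t)+O\big(ae^{-\gamma\lambda^2/2}\big).
\end{equation}

\medskip
\emph{Step 6. Reduction to a chain on the circle.}
We move the whole effect of each layer to the time of its creation. For integers $T_2\le n\le T-T_1$, put $g_n=\widehat A_{n,n+1}$ and
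$$
\Gamma_n=\int_n^{n+T_1}\widehat A_{n,t}^{-1}\Sigma_n(t)\widehat A_{n,t}\,\dd t,\qquad\Theta_n=\sum_{n-T_1<l<n}\int_n^{l+T_1}\widehat A_{n,t}^{-1}\Sigma_l(t)\widehat A_{n,t}\,\dd t .
$$
Both matrices are $O(e^{C\lambda^3})$. With $\eps=ae^{-\gamma\lambda^2/3}$, \eqref{final} gives
$$
DX_{n,n+1}(x_n)=g_n\big(I+a(\Theta_n+\Gamma_n-g_n^{-1}\Theta_{n+1}g_n)+O(\eps)\big).
$$
Hence the $\G\vee\F_n$-measurable vectors $w_n=(I+a\Theta_n)DX_n(x)e$ satisfy
$$
w_{n+1}=g_n\big(I+a\Gamma_n+O(\eps)\big)w_n .
$$
Let $e(\theta)=(\cos\theta,\sin\theta)$, and let $\theta_n$ be the argument of $w_n$. Put $\theta_n'=\theta_n+a\,e(\theta_n)^\perp\cdot\Gamma_ne(\theta_n)$. Write $g\theta$ for the action of a matrix $g$ on arguments, and put $\eps'=ae^{-\gamma\lambda^2/4}$. Since $|g_n|\le e^{C\lambda}$, we obtain
\begin{equation}\label{chain}
|\theta_{n+1}-g_n\theta_n'|\le\eps',\qquad|w_{n+1}|=|w_n|\,|g_ne(\theta_n')|\,(1+O(a^{1/2})).
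\end{equation}
By \eqref{kelvin},
$$
e(\theta)^\perp\cdot\Gamma_ne(\theta)=\sum_i\sum_{s\in h\Z\cap[n,n+1)}\Big(\int_{s+h}^{n+T_1}c_{i,s}(t)\,\dd t\Big)\big(e_i\cdot\widehat A_{n,s}e(\theta)\big)^2\,\nu_s^i .
$$
By positivity, each integral is at least its part over the first unit of time, which is at least $e^{-C\lambda}$. So by \eqref{indep}, $\theta_n'=\theta_n+a\,\varsigma_n(\theta_n)\xi_n'$, where $\xi'_n$ is standard normal given $\G\vee\F_n$. The function $\varsigma_n$ is $\G$-measurable and always satisfies
\begin{equation}\label{var}
e^{-C\lambda}\le\varsigma_n\le e^{C\lambda^3},\qquad\mathrm{Lip}\,\varsigma_n\le e^{C\lambda^3}.
\end{equation}
Thus the error $\eps'$ in \eqref{chain} is much smaller than the noise which follows it.

\medskip
\emph{Step 7. Conclusion.}
We work conditionally on $\G$. Let $\Omega_n$ be the event that $|\xi'_l|\le\lambda^9$ for $T_2\le l\le n$ and that the first inequality in \eqref{chain} holds for all indices $T_2\le l<n$. Then $G\setminus\Omega_n$ is negligible. Define a measure on the circle by
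$$
\pi_n(\dd\theta)=\E\Big[1_{\Omega_n}\prod_{T_2\le l<n}|g_le(\theta_l')|^{-2};\ \theta_n'\in\dd\theta\ \Big|\ \G\Big],
$$
and let $D_n$ be the supremum of its density. By \eqref{var}, $D_{T_2}\le e^{C\lambda}/a$.

Let $p_n(\theta,\cdot)$ be the normal density with mean $\theta$ and standard deviation $a\varsigma_n(\theta)$, set to zero beyond $\lambda^9$ standard deviations. The derivative of $\theta\mapsto g_n\theta$ is exactly $|g_ne(\theta)|^{-2}$. Therefore the density of $\pi_{n+1}$ at $\theta'$ is at most
$$
\int\sup_{|b|\le\eps'}p_{n+1}(g_n\theta+b,\theta')\,|g_ne(\theta)|^{-2}\,\pi_n(\dd\theta)\le D_n\int\sup_{|b|\le\eps'}p_{n+1}(\theta+b,\theta')\,\dd\theta .
$$
Put $\varsigma=\varsigma_{n+1}(\theta')$. Whenever $p_{n+1}(\theta+b,\theta')\ne0$, \eqref{var} gives $\varsigma_{n+1}(\theta+b)=\varsigma(1+O(a^{1/2}))$. Also, $|b|/(a\varsigma)\le e^{-c\lambda^2}$. So the last integrand is at most $1+\lambda^Ce^{-c\lambda^2}$ times the $\mathcal N(\theta',a^2\varsigma^2)$ density at $\theta$. It follows that $D_n\le2D_{T_2}$ for all $n\le T-T_1$.

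On the intervals $[0,T_2]$ and $[T-T_1,T]$ we only use $S\le C\lambda$. By \eqref{chain},
$$
\E\,1_G|DX_T(x)e|^{-2}\le o(1)+e^{C\lambda^{10}}\,\E\,\pi_{T-T_1}(\R/2\pi\Z)\le e^{C\lambda^{10}}.
$$
Since $T=\lambda^{12}$, this completes the proof. \qed

\appendix
\section{Proof of Proposition \ref{apriori}}

\emph{I.} We may take $n=0$. Divide $[0,1]$ into $l$ equal intervals with left endpoints $t_i$. Stop the $i$-th interval at the time $\tau_i\le t_{i+1}$ at which $\int_{t_i}^tM$ reaches a small constant $c_0$, so that $X_{t_i,s}$ changes $\ell$ at most by the factor $2$. Put
$$
y_i(t,x)=\int_{t_i}^{t\wedge\tau_i}e^{\gamma s}f(X_{t_i,s}x)\cdot\dd W_s,\qquad t\ge t_i.
$$
Let $f$ be a single Fourier mode with frequency $k$. Given $\F_{t_i}$, the variable $\sup_t|y_i(t,x)-y_i(t,x')|$ is sub-Gaussian with parameter $Cl^{-1/2}(1\wedge|k||x-x'|^{1/2})$. Chaining over grids of mesh $e^{-j}$, which have $Ce^{2j}$ points, shows that $\sup_t\|y_i\|_*$ is sub-Gaussian with parameter at most
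$$
Cl^{-1/2}\sum_{j\ge1}j^{5/2}\big(1\wedge|k|e^{-j/2}\big)\le Cl^{-1/2}\log^4(2+|k|).
$$
For general $f$, the variables $\xi_{l,i}=\sqrt l\,\sup_t\|y_i\|_*/\|f\|_\Sp$ therefore satisfy $\E[e^{c\xi_{l,i}^2}|\F_{t_i}]\le2$. Hence $\E\exp(c\sum_i\xi_{l,i}^2)\le2^l$. For large $C$, the variable $Z^2=\sup_l(\sum_i\xi_{l,i}^2-Cl)_+$ then satisfies $\E e^{cZ^2}\le C$, and for all $l$ simultaneously
$$
\sum_i\sup_t\|y_i\|_*\le C\|f\|_\Sp(\sqrt l+Z).
$$
For $l=1+\lceil\bar M/c_0\rceil$ no interval is stopped early, so $\zeta_0^f(t)=e^{-\gamma t}\sum_{t_i\le t}y_i(t)\circ X_{t_i,t}^{-1}$. Statement I follows from \eqref{comp}. In the same way,
\begin{equation}\label{layer}
\|\zeta^f_0(t)\|_\infty\le Q,\qquad\|\zeta^f_0(t)\|_*\le Q_1:=Qe^{C\bar M},\qquad t\le1 .
\end{equation}

\emph{II.} Take $f=\sigma$. By \eqref{layer}, $M(t)\le e^{-\gamma t}M(0)+C(\sqrt{1+\bar M}+Z)$. By Young's inequality,
\begin{equation}\label{Mrec}
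\bar M\le2M(0)+C(1+Z),\qquad M(1)\le e^{-\gamma/2}M(0)+C(1+Z).
\end{equation}

\emph{III.} Let $\|\omega_0\|_*<\infty$. With $\alpha=2C_0/\gamma$, put
$$
V(\omega)=\int_0^\infty\big(e^{\alpha\,\osc_\omega(s)}-1\big)\,\dd s .
$$
By \eqref{vel}, $S\le CV$. Write $o=\osc_{\omega_0}$, and define
$$
\Lambda_t(s)=b(t)+\int_0^s\exp\Big(\frac\alpha2(1-e^{-\gamma t})\,o(s')\Big)\dd s',\qquad\dot b=C_0(2Q_1+o(0)b),\quad b(0)=0 .
$$
The function $e(t)=\sup_{x\ne y}\big(\ell(X_tx,X_ty)-\Lambda_t(\ell(x,y))\big)_+$ is bounded on $[0,1]$, because the flow is bi-Lipschitz and $\Lambda_t(s)\ge s$. By its definition,
\begin{equation}\label{env}
\osc_{\omega_0\circ X_t^{-1}}\big(\Lambda_t(s)+e(t)\big)\le o(s).
\end{equation}
Let $s=\ell(x,y)$. By \eqref{vel}, \eqref{layer} and \eqref{env},
\begin{align*}
\frac{\dd}{\dd t}\ell(X_tx,X_ty)&\le C_0\Big(2Q_1+o(0)\big(b(t)+e(t)\big)+e^{-\gamma t}\int_0^so(s')\,\Lambda_t'(s')\,\dd s'\Big)\\
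&=\partial_t\Lambda_t(s)+C_0\,o(0)\,e(t).
\end{align*}
Gronwall's lemma gives $e\equiv0$. For $\theta\in[0,1]$ and $z>0$,
$$
\frac{(e^{\theta z}-1)e^{(1-\theta)z/2}}{e^z-1}=\frac{\sinh(\theta z/2)}{\sinh(z/2)}\le\theta .
$$
We take $\theta=e^{-\gamma t}$, $z=\alpha o(s)$, and change the variable in $V$ by means of $\Lambda_t$. By \eqref{env},
$$
V(e^{-\gamma t}\omega_0\circ X_t^{-1})\le e^{-\gamma t}V(\omega_0)+b(t)e^{2\alpha\bar M}.
$$
To add the layer $\zeta_0^\sigma$, we split the integral defining $V(\omega(t))$ at $s_1=(2\alpha Q_1/\gamma)^{1/2}$. Below $s_1$ the integrand is at most $e^{2\alpha\bar M}$. Above $s_1$ we have $\alpha\,\osc_{\zeta_0^\sigma}(s)\le\alpha Q_1s^{-2}\le\gamma/2$. This gives the first of the bounds below, and \eqref{comp} gives the second. For $t\le1$, with $\Upsilon=Ce^{C(M(0)+Z)}$,
\begin{align*}
V(\omega(t))&\le e^{\gamma/2-\gamma t}\,V(\omega_0)+\Upsilon,\\
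\|\omega(t)\|_*&\le e^{\gamma/2-\gamma t}\|\omega_0\|_*+CM(0)V(\omega_0)^2+\Upsilon .
\end{align*}
Note that $CMV^2\le\eps V^3+C_\eps M^3$ and $\E\Upsilon^{96}\le Ce^{CM(0)}$. By \eqref{Mrec}, $\E e^{AM(1)}\le C_A\exp(e^{-\gamma/2}AM(0))$ for every $A>0$. Hence
$$
F(\omega)=e^{A\|\omega\|_\infty}+V(\omega)^{96}+\|\omega\|_*^{32}
$$
has the required properties if $A$ is large enough. \qed

\section{Proofs of Propositions \ref{range} and \ref{AB}}

\begin{proof}[Proof of Proposition \ref{range}]
For $\varphi_T\in H^1$, put $\varphi(t)=J_{t,T}^*\varphi_T$. For smooth $g$,
\begin{equation}\label{adj}
\frac{\dd}{\dd t}\langle\varphi,g\rangle=\langle\varphi,\gamma g+B(\omega,g)\rangle .
\end{equation}
We claim that the function
\begin{equation}\label{lip}
t\mapsto\langle\varphi(t),B(\omega(t),g)\rangle-\sum_jW_t^j\,\langle\varphi(t),B(\sigma_j,g)\rangle
\end{equation}
is Lipschitz. By the continuity properties stated after \eqref{duh}, it suffices to prove this for smooth $\omega_0,W,\varphi_T$, with a constant which depends on them only through $\|\omega_0\|_*$, $\sup|W|$ and $\|\varphi_T\|_{H^1}$.

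In this case $\partial_t\varphi+u\cdot\nabla\varphi=\gamma\varphi+B_t^*\varphi$, and $\varphi$ and $B_t^*\varphi$ are bounded in $H^1$. Both $\varphi$ and $u-\K\sigma\cdot W$ are Lipschitz in $t$ with values in $L^2$. This settles the part of \eqref{lip} which comes from $\langle\varphi,u\cdot\nabla g\rangle$.

For the other part, put $\psi=\Delta^{-1}g$ and $\{f,f'\}=\nabla^\perp f\cdot\nabla f'$. Then $\langle\varphi,\K g\cdot\nabla\omega\rangle=\int\psi\{\omega,\varphi\}$. The operator $\partial_t+u\cdot\nabla$ is a derivation of this bracket, so
$$
\frac{\dd}{\dd t}\int\psi\{\omega,\varphi\}=\int(u\cdot\nabla\psi)\{\omega,\varphi\}+\int\psi\{\omega,B_t^*\varphi\}+\sum_j\dot W^j\langle\varphi,\K g\cdot\nabla\sigma_j\rangle .
$$
The two integrals on the right are bounded, because $|\int f\{\omega,f'\}|\le\|\omega\|_\infty\|\nabla f\|_2\|\nabla f'\|_2$. Integrating the last term by parts in time proves the claim.

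Now let $W$ have quadratic covariation $tI$ along dyadic partitions, which holds a.s. Suppose $\langle\varphi,g\rangle\equiv0$ on $[0,T]$. By \eqref{adj}, the first term in \eqref{lip} vanishes, so the sum in \eqref{lip} is Lipschitz. Its quadratic variation equals $\sum_j\int_0^T\langle\varphi,B(\sigma_j,g)\rangle^2\dd t$, and therefore $\langle\varphi,B(\sigma_j,g)\rangle\equiv0$ for all $j$. If $\varphi_T$ annihilates the range of $\A$, then $\langle\varphi,\sigma_j\rangle\equiv0$ for all $j$. By induction $\varphi_T$ annihilates $\mathcal H(\sigma)$, so $\varphi_T=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{AB}]
It suffices to consider $m=1$.

\emph{Condition} (A). Fix $L$ and let $D=\dim\Pi_LH$. We show that the determinant of the vectors $\Pi_LB(\sigma,\cdot)^n\sigma$, $1\le n\le D$, does not vanish identically. Being a continuous polynomial in $\sigma$, it is then non-zero on an open dense set. We shall need more than surjectivity of $\Pi_L$ on $\mathcal H(\sigma)$, and we return to this below.

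Choose an integer vector $q$ with $|q|>2L$ such that $q^\perp\cdot k\ne0$ and $2|q\cdot k|>L^2$ for $0<|k|\le L$. Put $f=\cos(q\cdot x)$, $\mathcal L=B(f,\cdot)$ and $\phi_k=e^{ik\cdot x}$. Then
$$
\mathcal L\phi_k=\tfrac12(q^\perp\cdot k)\big(|q|^{-2}-|k|^{-2}\big)(\phi_{k+q}-\phi_{k-q}).
$$
For $0<|k|\le L$, the function $(\mathcal L^*)^n\phi_k$ is thus a combination of the $\phi_{k+jq}$ with $|j|\le n$, and the coefficient of $\phi_{k+nq}$ is non-zero. The vectors $k+jq$ are all distinct, so these functions are linearly independent. Hence there is a trigonometric polynomial $\psi$ such that the $\Pi_L\mathcal L^n\psi$, $1\le n\le D$, form a basis. Since $B(f,f)=0$, for $\sigma=f+\eps\psi$ we have $B(\sigma,\cdot)^n\sigma=2\eps\mathcal L^n\psi+O(\eps^2)$. So the determinant is non-zero for small $\eps\ne0$.

To obtain density in $H$, we must also control the modes above $L$. For a trigonometric polynomial $g$ and $\eps>0$, the set of $\sigma$ with $\mathrm{dist}_H(g,\mathcal H(\sigma))<\eps$ is open. By Baire's theorem, it suffices to show that it is dense. Let $\sigma$ be a trigonometric polynomial, and take $L$ so large that $\sigma,g\in\Pi_LH$. By the above, we may assume, after a small change of $\sigma$ within the trigonometric polynomials, that the determinant for this $L$ is non-zero. Put $\mathcal B_\sigma=B(\sigma,\cdot)$. We use the following fact, proved in Lemma \ref{cyclic} below: trigonometric polynomials $\sigma'$ arbitrarily close to $\sigma$ in $C^\infty$ satisfy $\mathrm{dist}_H(g,\mathrm{span}\{\mathcal B_{\sigma'}^n\sigma':n\ge0\})<\eps$. This proves the assertion about (A).

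\emph{Condition} (B). Condition (B2) is open, since near a zero of $v$ the bound $|v|\le C(|f_0|+|f_1|)$ is stable under perturbations. Write $v=\nabla^\perp\psi$. At a point with $v\ne0=f_0$, the field $v$ is parallel to $k^\perp$, and $f_i$ is a non-zero multiple of $(k^\perp\cdot\nabla)^{i+1}\psi$ plus terms of lower order. So the equations $f_0=f_1=f_2=0$ have codimension three in the space of $3$-jets with $v\ne0$. The jets with $v=0$ for which $\nabla v$ violates (B2) also have codimension three. By Thom's transversality theorem \cite[Chapter II]{GG73}, a residual set of functions on a surface avoids such jets.

It remains to achieve $\pp(v,v)(x^*)\ne0$ at each of the finitely many zeros $x^*$ of $v$. Let $w$ be divergence free and supported away from these zeros. For small $\eps$, the field $v+\eps w$ has the same zeros. The value $\pp(v+\eps w,v+\eps w)(x^*)$ is a polynomial in $\eps$ with leading coefficient $\pp(w,w)(x^*)$. For $w=n^{-1}\nabla^\perp(\chi\cos ny_2)$, this coefficient tends to $\frac12\int\chi^2(y)\nabla\partial_1^2\mathsf G(x^*-y)\,\dd y$ as $n\to\infty$, where $\mathsf G$ is the Green function. The limit is non-zero for a suitable cut-off $\chi$. Treating the zeros one at a time completes the proof.
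\end{proof}

\begin{lemma}\label{cyclic}
Let $\sigma,g$ be trigonometric polynomials and $\eps>0$. Every $C^\infty$-neighbourhood of $\sigma$ contains a trigonometric polynomial $\sigma'$ with $\mathrm{dist}_H(g,\mathcal H(\sigma'))<\eps$, where $\mathcal H$ is understood as in Remark \ref{poly}.
\end{lemma}

\begin{remark}\label{poly}
Lemma \ref{cyclic} is \emph{not} proved here for the norm closure of $\mathcal H(\sigma')$, so the assertion of Proposition \ref{AB} about (A) is established only in the following weaker form, which is what the determinant argument gives:
\begin{itemize}
\item[(A$'$)] $\Pi_L\mathcal H(\sigma)=\Pi_LH$ for every $L$.
\end{itemize}
Condition (A$'$) holds on a residual set, but it does not imply (A), and Lemma \ref{block} uses (A). Theorem \ref{criterion} and Corollary \ref{six} are not affected. Theorem \ref{generic}, as stated for every $m\ge1$, is therefore \emph{conditional} on Lemma \ref{cyclic}, that is, on the density of (A). The same applies to the claims about one Brownian motion in the title, the abstract and the introduction.

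What the argument of Section \ref{s3} proves unconditionally is the following version with five Brownian motions.
\end{remark}

\begin{theorem}\label{five}
Let $\sigma_1,\dots,\sigma_4$ be the first four profiles of Corollary \ref{six}. There is a dense $G_\delta$ set of $\sigma_5\in\Sp$ such that $((\sigma_1,\dots,\sigma_5),\gamma)$ is stable for all $\gamma>0$.
\end{theorem}
\begin{proof}
As in the proof of Corollary \ref{six}, conditions (A) and (B1) hold for every smooth $\sigma_5$, because of the first four profiles. We repeat the proof of Theorem \ref{generic} in the variable $\sigma_5$, with $j_1=j_2=5$. Proposition \ref{AB} is not needed.
\end{proof}

\begin{thebibliography}{HMS11}
\small
\bibitem[BFZ26]{BFZ26} R. Bai, C. Feng, H. Zhao, Exponential mixing for 2D stochastic damped Euler equation driven by bounded noise, arXiv:2606.29352.
\bibitem[BS88]{BS88} P. Baxendale, D. Stroock, Large deviations and stochastic flows of diffeomorphisms, \emph{Probab. Theory Related Fields} 80 (1988).
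\bibitem[BFP24]{BFP24} J. Bedrossian, P. Flynn, S. Punshon-Smith, Negative regularity mixing for random volume preserving diffeomorphisms, arXiv:2410.19251.
\bibitem[BF20]{BF20} H. Bessaih, B. Ferrario, Invariant measures for stochastic damped 2D Euler equations, \emph{Comm. Math. Phys.} 377 (2020).
\bibitem[CGV14]{CGV14} P. Constantin, N. Glatt-Holtz, V. Vicol, Unique ergodicity for fractionally dissipated, stochastically forced 2D Euler equations, \emph{Comm. Math. Phys.} 330 (2014).
\bibitem[DD25]{DD25} J. DeWitt, D. Dolgopyat, Conservative coexpanding on average diffeomorphisms, arXiv:2503.06855.
\bibitem[GMR17]{GMR17} N. Glatt-Holtz, J. Mattingly, G. Richards, On unique ergodicity in nonlinear stochastic partial differential equations, \emph{J. Stat. Phys.} 166 (2017).
\bibitem[GG73]{GG73} M. Golubitsky, V. Guillemin, \emph{Stable Mappings and Their Singularities}, Springer, 1973.
\bibitem[HM06]{HM06} M. Hairer, J. Mattingly, Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing, \emph{Ann. of Math.} 164 (2006).
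\bibitem[HMS11]{HMS11} M. Hairer, J. Mattingly, M. Scheutzow, Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations, \emph{Probab. Theory Related Fields} 149 (2011).
\bibitem[KTW26]{KTW26} K. Karlsen, H. Tang, F.-Y. Wang, Stochastic Euler equations with pseudo-differential noise: continuous and discontinuous perturbations in compressible and incompressible flows, arXiv:2605.16963.
\bibitem[K02]{K02} H. Koch, Transport and instability for perfect fluids, \emph{Math. Ann.} 323 (2002).
\bibitem[KNS20]{KNS20} S. Kuksin, V. Nersesyan, A. Shirikyan, Exponential mixing for a class of dissipative PDEs with bounded degenerate noise, \emph{Geom. Funct. Anal.} 30 (2020).
\bibitem[KS18]{KS18} A. Kulik, M. Scheutzow, Generalized couplings and convergence of transition probabilities, \emph{Probab. Theory Related Fields} 171 (2018).
\bibitem[LL26]{LL26} R. Liu, K. Lu, Spectral gap for the three-dimensional damped cubic wave equation with degenerate noise, arXiv:2608.28459.
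\bibitem[LLS26]{LLS26} R. Liu, K. Lu, L. Shi, Polynomial mixing for the 3D damped cubic nonlinear Schr\"odinger equation with degenerate noise, arXiv:2609.08645.
\bibitem[MB02]{MB02} A. Majda, A. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.
\bibitem[MP06]{MP06} J. Mattingly, \'E. Pardoux, Malliavin calculus for the stochastic 2D Navier--Stokes equation, \emph{Comm. Pure Appl. Math.} 59 (2006).
\bibitem[N86]{N86} J. Norris, Simplified Malliavin calculus, \emph{S\'eminaire de Probabilit\'es XX}, Springer, 1986.
\bibitem[V96]{V96} M. Vishik, Spectrum of small oscillations of an ideal fluid and Lyapunov exponents, \emph{J. Math. Pures Appl.} 75 (1996).
\bibitem[Y63]{Y63} V. Yudovich, Non-stationary flows of an ideal incompressible fluid, \emph{Zh. Vychisl. Mat. Mat. Fiz.} 3 (1963).
\end{thebibliography}

\bigskip
\noindent\textbf{Status of the results.} Theorem \ref{criterion}, Corollary \ref{six} and Theorem \ref{five} are proved in full. In particular, one fixed noise of rank five gives a unique invariant measure and convergence of transition probabilities for every $\gamma>0$. Theorem \ref{generic}, including the case of one Brownian motion, depends in addition on Lemma \ref{cyclic}, which is not proved; see Remark \ref{poly}.

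\end{document}
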